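# Null controllability in one space dimension: measurable coefficients, the sharp cost of a potential, and the critical growth $s\log^2 s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real, uniformly parabolic equation in divergence form on an interval, with coefficients that are only bounded and measurable in $(t,x)$, is null controllable from every space-time set of positive measure. A potential $V(t,x)$ contributes $\exp(C\|V\|_\infty^{1/2})$ to the cost, in place of the classical $\exp(C\|V\|_\infty^{2/3})$. We then prove global null controllability, in any time, for nonlinearities of growth $O(|s|\log^2|s|)$. In dimension one this closes the gap $3/2\le p\le2$ left by Fernández-Cara and Zuazua, endpoint included. The linear estimate also holds for finite-difference schemes, uniformly in the mesh and without a remainder term.

## 1. Results

All functions are real valued. Fix $\kappa\ge1$, put $Q_T=(0,T)\times(0,1)$, and write $E_t=\{x:(t,x)\in E\}$. Solutions are weak solutions in $C([0,T];L^2)\cap L^2(0,T;H^1_0)$.

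**Theorem 1.** *Let $a,V\in L^\infty(Q_T)$ with $\kappa^{-1}\le a\le\kappa$, and let $E\subset Q_T$ be measurable.*

*(a) Suppose $|E_t|\ge\mu>0$ for a.e. $t$. Every solution of $u_t-(au_x)_x+Vu=0$ satisfies*
$$\|u(T)\|_{L^2}\le \exp\Big(C\big(1+\tfrac1T+\|V\|_\infty^{1/2}\big)+T\|V\|_\infty\Big)\iint_E|u|,\qquad C=C(\kappa,\mu).\tag{1}$$

*(b) Suppose only that $|E|>0$, and let $b_1,b_2\in L^\infty(Q_T)$. Every solution of*
$$u_t-(au_x+b_1u)_x+b_2u_x+Vu=0$$
*satisfies $\|u(T)\|_{L^2}\le C\iint_E|u|$. Here $C$ depends only on $\kappa,T,E$ and bounds for $b_1,b_2,V$.*

By duality, these equations are null controllable by bounded controls supported in $E$.

The terms $1/T$ and $\|V\|_\infty^{1/2}$ in (1) are optimal. For the first, see [Mi1]. For the second, take $a=1$, and let $V=0$ on an interval away from the observation region and $V=M$ elsewhere. The first eigenvalue stays bounded as $M\to\infty$, while the normalized first eigenfunction is $O(e^{-c\sqrt M})$ on the observation region.

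**Theorem 2.** *Let $\omega\subset(0,1)$ be open and nonempty. Let $a(t,x,s)$ and $f(t,x,s)$ be measurable in $(t,x)$ and continuous in $s$, with*
$$\kappa^{-1}\le a\le\kappa,\qquad |f(t,x,s)|\le K|s|\log^2(e+|s|)$$
*for some $K>0$. For every $T>0$ and $y_0\in L^\infty(0,1)$ there are $v\in L^2(Q_T)$ and a bounded solution of*
$$y_t-\big(a(t,x,y)y_x\big)_x+f(t,x,y)=\mathbf 1_\omega v,\qquad y(0)=y_0,$$
*such that $y(T)=0$.*

There is no sign condition on $f$, and no smallness condition on $K$ or $y_0$.

For the discrete result, take a mesh $0=x_0<\dots<x_n=1$ with steps $h_{i+1/2}=x_{i+1}-x_i\in[1/(\kappa n),\kappa/n]$. Put $h_i=(h_{i-1/2}+h_{i+1/2})/2$ and $|y|_h^2=\sum h_iy_i^2$. For measurable $a_{i+1/2}(t)\in[\kappa^{-1},\kappa]$ and zero boundary values, set
$$(\mathcal A_hy)_i=-\frac1{h_i}\Big(a_{i+1/2}\frac{y_{i+1}-y_i}{h_{i+1/2}}-a_{i-1/2}\frac{y_i-y_{i-1}}{h_{i-1/2}}\Big).$$

**Theorem 3.** *Let $\omega\subset(0,1)$ be an interval containing at least four mesh points, and let $T>0$.*

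*(a) For bounded measurable $V_i(t)$, every initial state of $\dot y+\mathcal A_hy+Vy=\mathbf 1_\omega v$ can be driven exactly to $y(T)=0$ with*
$$\operatorname*{ess\,sup}_t|v(t)|_h\le\exp\Big(C\big(1+\tfrac1T+\|V\|_\infty^{1/2}\big)+T\|V\|_\infty\Big)|y(0)|_h,\qquad C=C(\kappa,|\omega|).$$

*(b) Let $G$ be continuous with $|G(s)|\le K\log^p(e+|s|)$, where $0\le p<2$. Every initial state of $\dot y+\mathcal A_hy+yG(y)=\mathbf 1_\omega v$ with $\max_i|y_i(0)|\le R$ can be driven exactly to $y(T)=0$. The bound on the control depends only on $\kappa,|\omega|,K,p,T,R$.*

### Previous results

*Rough coefficients.* Null controllability for regular coefficients is classical [FI, LR]. In one dimension it is known for time-independent diffusion coefficients that are piecewise $C^1$ [BDL] or of bounded variation [FZ3]. Alessandrini and Escauriaza [AE] treated bounded measurable coefficients, all independent of time; see also [MRR]. Observability from measurable space-time sets was proved for the heat equation in [AEWZ]. It was recently extended to the Laplacian with a bounded potential $V(t,x)$ by X. Zhu [Z] in one dimension, and by Wang and Zhang [WZ] in all dimensions. To my knowledge, Theorem 1 is new for measurable $a(t,x)$ even when $V=0$ and $E$ is a cylinder.

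*Cost of a potential.* For general bounded $V(t,x)$ the known exponent is $2/3$ [FZ1]. It is optimal for systems in even dimensions [DZZ]. The exponent $1/2$ was known for time-independent potentials in one dimension [ZZ], and for nonnegative solutions [LB]. Estimate (1) is new even for $a=1$.

*Nonlinear equations.* Fernández-Cara and Zuazua [FZ2] proved global null controllability for $f(s)=o(|s|\log^{3/2}|s|)$. They also gave counterexamples of growth $|s|\log^p|s|$ for each $p>2$. Le Balc'h [LB] reached $p<2$ in large time, under a sign condition. Together with those counterexamples, Theorem 2 shows that in one dimension the growth bound $|s|\log^p(e+|s|)$ guarantees null controllability **if and only if $p\le2$**. For state-dependent diffusion, compare the local result of [Be].

*Discrete equations.* Boyer and Le Rousseau [BL] obtained uniformly bounded controls with a terminal error $e^{-c/h}$, for smooth coefficients and $p<3/2$. Nguyen [N], whose paper is our starting point, extended this to a diffusion coefficient with a jump, on smooth images of uniform grids. Uniform exact null controllability was known for the discrete Laplacian on uniform grids [LZ], also with potentials [ABM, LW].

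Our method is specific to real scalar equations in one dimension. We claim nothing in higher dimensions.

### Method

Up to an exponentially small error, we replace a solution by one that starts from a step function with few jumps. We divide it by a positive solution and measure the quotient on short windows, using its total variation and its endpoint values. This produces a *positive* supersolution in the two endpoints of the window, apart from a loss at local extrema. The total loss is bounded by a quantitative form of the lap-number principle [Ma]. Moser's logarithmic test function [Mo] then shows that the solution cannot stay small in one place and large in another. We carry this out for the discrete equation and pass to the limit.

## 2. Setting and the main estimate

Extend $u$ oddly and $a,V$ evenly, and rescale. We may then work on $\mathbb T=\mathbb R/\mathbb Z$, with a larger $\kappa$. Multiplying $u$ by $e^{-t\|V\|_\infty}$ leads to
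$$u_t=(au_x)_x-qu,\qquad 0\le q\le M,\tag{C}$$
with $M=2\|V\|_\infty$. The discrete counterpart, on $\mathbb Z/n\mathbb Z$ with $n\ge3$, is
$$\rho_i\dot u_i=n^2\big[a_i(u_{i+1}-u_i)-a_{i-1}(u_i-u_{i-1})\big]-\rho_iq_iu_i.\tag{D}$$
Here $\rho_i,a_i(t)\in[\kappa^{-1},\kappa]$ and $0\le q_i(t)\le M$.

For (D), put $h=1/n$ and $\|u\|^2=h\sum\rho_iu_i^2$, and identify $u$ with its piecewise affine interpolant at the nodes $ih$. For (C), put $h=0$ and $\|u\|=\|u\|_{L^2}$. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $\kappa$.

Both evolutions preserve positivity. They contract $\|\cdot\|$, the sup norm, and the $L^1$ norm (which is $h\sum\rho_i|u_i|$ for (D)). They also satisfy
$$\int_0^t\|u_x\|_{L^2}^2\le\frac\kappa2\|u(0)\|^2,\qquad \|u(t)\|_\infty\le Ct^{-1/4}\|u(0)\|\quad(0<t\le1).\tag{2}$$
The first bound is the energy inequality. The second follows from Nash's argument [Na]. That argument applies to both equations, since it uses only the energy inequality, $L^1$ contraction, duality, and $\|u\|_2^6\le C\|u\|_1^4(\|u\|_2^2+\|u_x\|_2^2)$.

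**Proposition 4.** *There is $C_1=C_1(\kappa)\ge1$ with the following property. Let $u$ solve (C) or (D) with $\|u(0)\|\le1$, and let*
$$0<\tau\le1,\qquad\Lambda\ge\max(C_1,\tau^{-1/2},M\tau).$$

*(i) For each $t\in[\tau/2,\tau]$, there are at most $C_1\sqrt{\Lambda/\tau}$ disjoint open arcs on each of which $|u(t)|$ takes both a value $<e^{-13\Lambda}$ and a value $>e^{-10\Lambda}$.*

*(ii) Let $0<\gamma\le1$, $\ell=\max(\gamma\sqrt{\tau/\Lambda},3h)$ and $\ell\le\delta\le1$. Call $t\in[\tau/2,\tau]$ bad if $|u(t)|<e^{-9\Lambda}$ on some closed arc of length $\ell$, while $|u(t)|>e^{-\Lambda}$ at some point at distance less than $\delta$ from that arc. The set $\mathcal B$ of bad times satisfies*
$$|\mathcal B|\le C_1\gamma^{-2}\delta/\Lambda.$$

## 3. Proof of Proposition 4

Steps 1–4 concern (D), which we write as $\dot u=-H(t)u$. The matrix $H(t)$ is symmetric for the inner product of $\|\cdot\|$. All functions below are Lipschitz in time, and differential relations hold almost everywhere. Put
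$$\varepsilon=e^{-13\Lambda},\qquad \ell_0=\max(\sqrt{\tau/\Lambda},h).$$

### Step 1. Reduction to data with few jumps

We claim that there are $t_0\le\tau/4$ and a solution $\tilde u$ on $[t_0,\tau]$ such that:

- $\|\tilde u(t_0)\|_\infty\le C\Lambda$;
- at most $C/\ell_0$ of the increments $\tilde u_{k+1}(t_0)-\tilde u_k(t_0)$ are nonzero;
- $\|u(t)-\tilde u(t)\|_\infty\le\varepsilon$ for $\tau/2\le t\le\tau$.

By (2), we can choose $t_0\le\tau/4$ with $\|u_x(t_0)\|_{L^2}^2\le2\kappa/\tau$. The total variation and sup norm of $u(t_0)$ are then at most $C\Lambda$. Let $N=\lceil C'\sqrt{\Lambda/\tau}\rceil$, with $C'=C'(\kappa)$ chosen below. If $N\ge n$, take $\tilde u=u$.

Otherwise, let $U$ be the propagator from $t_0$ to $t_0+\tau/8$. By the min-max principle, the $j$-th eigenvalue of $H(t)$ is at least
$$4\kappa^{-2}n^2\sin^2(\pi\lfloor j/2\rfloor/n)\ge4\kappa^{-2}(j-1)^2.$$
By Liouville's formula, the logarithmic derivative of the volume spanned by $N+1$ independent solutions is minus the trace of $H(t)$ compressed to their span. It is therefore at most $-\frac43\kappa^{-2}(N+1)N^2$. This bounds the product of the $N+1$ largest singular values of $U$. Hence the $(N+1)$-st singular value is at most $e^{-N^2\tau/(6\kappa^2)}$.

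Consider the vectors that agree with $u(t_0)$ at node $0$ and have the same projection on the first $N$ right singular vectors of $U$. Their increments form an affine space defined by $N+1$ linear equations, one of which expresses periodicity. Among the elements of least $\ell^1$ norm, choose one with smallest support.

As in Carathéodory's theorem, this element has at most $N+1$ nonzero entries. Otherwise some nonzero solution of the homogeneous equations is supported on those entries. The $\ell^1$ norm is locally affine in that direction, hence constant by minimality, and we can move until an entry vanishes.

Let $\tilde u(t_0)$ be the resulting vector. Its total variation does not exceed that of $u(t_0)$, so the first two properties hold. Apply $U$ to $u(t_0)-\tilde u(t_0)$, and then use (2) for a further time $\tau/8$. For $t\ge\tau/2$ we get
$$\|u(t)-\tilde u(t)\|_\infty\le C\Lambda^{3/2}e^{-N^2\tau/(6\kappa^2)}\le\varepsilon,$$
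provided $C'$ is large.

### Step 2. The total loss at extrema

Let $g$ solve (D) with $g(t_0)=1$. Then $e^{-\Lambda}\le g\le1$ on $[t_0,\tau]$. Define
$$(L\varphi)_k=\alpha_k(\varphi_{k+1}-\varphi_k)+\beta_k(\varphi_{k-1}-\varphi_k),\qquad 
\alpha_k=\frac{n^2a_kg_{k+1}}{\rho_kg_k},\quad\beta_k=\frac{n^2a_{k-1}g_{k-1}}{\rho_kg_k}.$$
For every $\varphi$ we have Doob's identity
$$(\partial_t+H)(g\varphi)=g(\partial_t-L)\varphi.\tag{3}$$
Thus $z=\tilde u/g$ solves $\dot z=Lz$, and $|z|\le C\Lambda$ by the maximum principle.

Put $d_k=z_{k+1}-z_k$ and $\sigma_k=\operatorname{sgn}d_k$, with $\operatorname{sgn}0=0$. Set
$$e_k=(\sigma_k-\sigma_{k-1})\dot z_k=\alpha_k\big(|d_k|-\sigma_{k-1}d_k\big)+\beta_k\big(|d_{k-1}|-\sigma_kd_{k-1}\big).\tag{4}$$
Both terms on the right are nonnegative. Define
$$\psi(s)=\operatorname{arsinh}(s/\varepsilon),\qquad B(t)=\sum_k|\psi(z_{k+1})-\psi(z_k)|,\qquad r_k=\frac{e_k}{\sqrt{z_k^2+\varepsilon^2}}.$$
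Summation by parts gives $\dot B=-\sum_kr_k$. By Step 1, $B(t_0)\le C\Lambda/\ell_0$. Therefore
$$B(t)+\int_{t_0}^t\sum_kr_k\le C\Lambda/\ell_0\le C\Lambda^{5/2}.\tag{5}$$

This proves (i). Indeed, the quotient of the interpolants of $\tilde u$ and $g$ is monotone between consecutive nodes, so $B$ is the total variation of $\psi(\tilde u/g)$ on $\mathbb T$. Where $|u|<\varepsilon$, we have $|\psi|\le\operatorname{arsinh}(2e^\Lambda)\le2\Lambda$. Where $|u|>e^{-10\Lambda}$, we have $|\psi|\ge\operatorname{arsinh}(e^{3\Lambda}-1)\ge3\Lambda$. Each arc in (i) therefore contributes at least $\Lambda$ to $B$.

### Step 3. A positive supersolution on the space of windows

Let $m=\lfloor\ell/h\rfloor$, so that $3\le m\le n$ and $\ell/2\le m/n\le\ell$. A *window* is a pair of integers $p=(i,j)$ of length $j-i\in[0,m]$, taken modulo $(n,n)$. Put
$$D_p=\varepsilon+\sum_{i\le k<j}|d_k|,\qquad s_p=z_i+z_j,\qquad F_p=F(D_p,s_p),$$
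where
$$F(D,s)=8D+\sqrt{D^2+s^2}.$$
For $i\le k\le j$ we have $2|z_k|\le|s_p|+D_p$. Also $\psi'(s)\ge(\varepsilon+|s|)^{-1}$. These two facts give
$$\varepsilon+\max_{i\le k\le j}|z_k|\ \le\ F_p\ \le\ C(1+B)\Big(\varepsilon+\max_{i\le k\le j}|z_k|\Big).\tag{6}$$

Let $\mathcal L$ be the sum of $L$ acting on $i$ and $L$ acting on $j$. For $0<j-i<m$ we have $\dot s_p=(\mathcal Ls)_p$, and
$$\dot D_p=\sigma_{j-1}\dot z_j-\sigma_i\dot z_i-\sum_{i<k<j}e_k,$$
$$(\mathcal LD)_p=\alpha_j|d_j|-\beta_j|d_{j-1}|-\alpha_i|d_i|+\beta_i|d_{i-1}|.$$
Substituting $\dot z_k=\alpha_kd_k-\beta_kd_{k-1}$ and using (4), we find
$$\dot D_p\ge(\mathcal LD)_p-\sum_{k=i}^je_k.\tag{7}$$

Moving one endpoint of a window by one step moves $(D,s)$ parallel to $(1,1)$ or $(1,-1)$. In the half-plane $D>0$, the function $\sqrt F$ is concave along both directions. To see this, write $R=\sqrt{D^2+s^2}$. The derivatives along $(1,\pm1)$ satisfy
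$$F'\ge8-\sqrt2>6,\qquad 0\le F''\le2/R,\qquad F\le9R,$$
so $2FF''\le36<(F')^2$.

Let $w_p=\sqrt{F_p}$. We have $0<\partial_D\sqrt F\le5/\sqrt F$. Concavity, (7) and the lower bound in (6) now give
$$\dot w_p\ge(\mathcal Lw)_p-5w_p\sum_{k=i}^jr_k.$$
Finally, put $W_p=g_ig_jw_p$ and $\pi_p=\rho_i\rho_j$. Applying (3) in each variable, we obtain, for $0<j-i<m$,
$$\pi_p\dot W_p\ge\sum_{p'\sim p}c_{pp'}(W_{p'}-W_p)-\pi_p\Big(2M+5\sum_{k=i}^jr_k\Big)W_p.\tag{8}$$
Here the edge $(i,j)\sim(i,j+1)$ has weight $n^2\rho_ia_j$, and the edge $(i,j)\sim(i+1,j)$ has weight $n^2a_i\rho_j$. These weights are symmetric and comparable to $n^2$. By (5) and (6), $|\log W_p|\le C\Lambda$.

### Step 4. The logarithmic estimate

Let $\eta_p=\sin(\pi(j-i)/m)$ and
$$\mathcal E(t)=\sum_p\pi_p\eta_p^2\log W_p.$$
Then $|\mathcal E|\le Cnm\Lambda$. Multiply (8) by $\eta_p^2/W_p$ and sum over $p$. An edge $pp'$ contributes $c_{pp'}$ times
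$$\eta_p^2\Big(\frac{W_{p'}}{W_p}-1\Big)+\eta_{p'}^2\Big(\frac{W_p}{W_{p'}}-1\Big).$$
If $\eta_p\eta_{p'}=0$, this is at least $-(\eta_p-\eta_{p'})^2$. Otherwise, with $\theta_{pp'}=\log(W_{p'}/\eta_{p'})-\log(W_p/\eta_p)$, it equals
$$2\eta_p\eta_{p'}(\cosh\theta_{pp'}-1)-(\eta_p-\eta_{p'})^2\ \ge\ \eta_p\eta_{p'}\theta_{pp'}^2-(\pi/m)^2.$$
There are $2nm$ edges, and each node belongs to at most $m^2$ windows with $\eta_p>0$. Hence
$$\dot{\mathcal E}\ge cn^2\sum_{\eta_p\eta_{p'}>0}\eta_p\eta_{p'}\theta_{pp'}^2-Cnm\Big(\ell^{-2}+M+\ell\sum_kr_k\Big),\tag{9}$$
where the first sum runs over edges.

Let $t$ be bad, and let $1\le d\le m-2$. The arc on which $u$ is small contains a window $p$ of length $d$. On this window $|z|\le2e^{-8\Lambda}$, so (5) and (6) give $W_p^2\le e^{-7\Lambda}$ when $C_1$ is large.

Some translate $p^*$ of $p$, by at most $3\delta n$ steps, contains a node where $|u|>e^{-\Lambda}$. At that node $\varepsilon+|z|\ge|u|$, so $W_{p^*}^2\ge e^{-5\Lambda}$. Thus
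$$\log W_{p^*}-\log W_p\ge\Lambda,\qquad \eta_{p^*}=\eta_p.$$

The windows of lengths $d$ and $d+1$ form a cycle. In it, $p$ and $p^*$ are joined by a simple path with at most $6\delta n$ edges. By Cauchy–Schwarz, the sum of $\theta^2$ along this path is at least $\Lambda^2/(6\delta n)$. Different values of $d$ use disjoint sets of edges, and
$$\sum_{d=1}^{m-2}\sin\frac{\pi d}m\,\sin\frac{\pi(d+1)}m=\frac m2\cos\frac\pi m\ge\frac m4.$$
So at bad times the first term on the right of (9) is at least $cnm\Lambda^2/\delta$.

Integrate (9) over $[t_0,\tau]$, divide by $nm$, and use (5) and $\ell\le3\ell_0$:
$$\frac{\Lambda^2}\delta|\mathcal B|\le C\Big(\Lambda+\frac\tau{\ell^2}+M\tau+\frac{\ell\Lambda}{\ell_0}\Big)\le C\gamma^{-2}\Lambda.$$
This proves (ii) for (D).

### Step 5. The continuous equation

Mollify $a$ and $q$, and approximate $u(0)$ by smooth functions of norm less than $1$. The corresponding solutions converge to $u$ in $C([0,\tau];L^2)$ by the energy estimate. By Nash's Hölder estimate [Na], they converge uniformly on $[\tau/2,\tau]\times\mathbb T$.

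For smooth data, take (D) with $\rho_i=1$, $a_i=a(t,(i+\frac12)h)$ and $q_i=q(t,ih)$. This scheme is consistent and contracts the sup norm, so it converges uniformly.

Thus on $[\tau/2,\tau]\times\mathbb T$, $u$ is a uniform limit of solutions of (D) with $h\to0$, with the same $\kappa$ and $M$, and with initial norm at most $1$. The inequalities on $|u|$ in (i) and (ii) are strict. Hence (i) passes to the limit, and each bad time for $u$ is bad for all late approximants. Fatou's lemma gives (ii). ∎

## 4. Proof of Theorems 1 and 3(a)

**Lemma 5.** *Let $u$ solve (C) or (D) with $\|u(0)\|\le1$, and let $I$ be a closed arc. Let $\Lambda\ge\tau^{-1/2}$ be large in terms of $\kappa$ and $|I|$. If $\int_0^\tau\|u\|_{L^2(I)}dt\le e^{-20\Lambda}$, then $|u(t)|<e^{-9\Lambda}$ on $I$ for all $t\in(0,\tau)$ outside a set of measure at most $\tau/8$.*

*Proof.* By Chebyshev's inequality and (2), we have $\|u\|_{L^2(I)}\le e^{-19\Lambda}$ and $\|u_x\|_{L^2}\le e^{\Lambda/2}$ outside a set of times of measure at most $(1+\kappa)e^{-\Lambda}\le\tau/8$. Now use
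$$\sup_Iu^2\le|I|^{-1}\|u\|_{L^2(I)}^2+2\|u\|_{L^2(I)}\|u_x\|_{L^2}.\qquad∎$$

**Lemma 6.** *Let $0<\mu\le1$ and $0<\tau\le\min(1,M^{-1/2})$. Assume one of the following.*

*(α) $u$ solves (C), $o(t)=\int_{E_t}|u|$, and $|E_t|\ge\mu$ on a subset of $(\tau/2,\tau)$ of measure at least $\tau/4$.*

*(β) $u$ solves (D), and $o(t)=\|u(t)\|_{L^2(I)}$ for an arc with $|I|\ge\max(\mu,3h)$.*

*There is $A=A(\kappa,\mu)$ such that, with $\Lambda=A/\tau$,*
$$\|u(\tau)\|\le e^{20\Lambda}\int_0^\tau o(t)\,dt+e^{-\Lambda/2}\|u(0)\|.$$

*Proof.* Normalize $\|u(0)\|=1$. We may assume $\int o\le e^{-20\Lambda}$. Take $\gamma=\mu/(5C_1)$ and $A$ large, so that Proposition 4 applies. We claim that, for a set of $t\in(\tau/2,\tau)$ of measure at least $\tau/8$, we have $|u(t)|<e^{-9\Lambda}$ on some closed arc of length $\ell$.

In case (β) this follows from Lemma 5, because $\ell\le|I|$ for large $A$.

In case (α), the set $\{x\in E_t:|u|\ge e^{-13\Lambda}\}$ has measure at most $\mu/2$, except for times of total measure at most $2\mu^{-1}e^{-7\Lambda}\le\tau/8$. So, for a set of $t\in(\tau/2,\tau)$ of measure at least $\tau/8$, the set $\{|u(t)|<e^{-13\Lambda}\}$ has measure at least $\mu/2$. Divide $\mathbb T$ into equal open arcs of length between $\ell$ and $2\ell$. That set meets at least $\mu/(4\ell)>C_1\sqrt{\Lambda/\tau}$ of them. By Proposition 4(i), $|u(t)|\le e^{-10\Lambda}$ on one of these arcs. This proves the claim.

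With $\delta=1$, the bad times have measure at most $C_1\gamma^{-2}\tau/A<\tau/8$. Hence $\|u(t)\|_\infty\le e^{-\Lambda}$ for some $t\le\tau$. It follows that $\|u(\tau)\|\le\sqrt\kappa\,e^{-\Lambda}\le e^{-\Lambda/2}$. ∎

We conclude by the telescoping argument of [Mi2, PW]. Given $t_*\ge0$ and $\tau_0\le\min(1,M^{-1/2})$, put
$$\tau_k=(40/41)^k\tau_0,\qquad t_k=t_*+41\tau_k,\qquad\Lambda_k=A/\tau_k.$$
Then $t_k-t_{k+1}=\tau_k$ and $20\Lambda_{k+1}=20\Lambda_k+\Lambda_k/2$. Suppose that $t_0\le T$ and that Lemma 6 applies on each interval $(t_{k+1},t_k)$. It gives
$$e^{-20\Lambda_k}\|u(t_k)\|-e^{-20\Lambda_{k+1}}\|u(t_{k+1})\|\le\int_{t_{k+1}}^{t_k}o.$$
Summing over $k$, we obtain
$$\|u(T)\|\le e^{20A/\tau_0}\int_0^To.\tag{10}$$

**Proof of Theorem 1(a).** Take $t_*=0$ and $\tau_0=\min(1,T/41,M^{-1/2})$ in (10), and undo the multiplication by $e^{-t\|V\|_\infty}$. ∎

**Proof of Theorem 3(a).** After time reversal and odd reflection, the adjoint system has the form (D) on $2n$ nodes, with
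$$\rho_i=nh_i,\qquad a_i=\frac{a_{i+1/2}}{4nh_{i+1/2}}.$$
At the two boundary nodes put $\rho=1$ and $V=0$. The equation holds there by symmetry.

If $\omega$ contains $k\ge4$ mesh points, then $k+1\ge|\omega|n/\kappa$. These points span an arc of $k-1\ge3$ cells, whose length is therefore at least $c|\omega|$. With the same $t_*$ and $\tau_0$ as above, (10) bounds $|u(T)|_h$ by the stated constant times $\int_0^T|\mathbf 1_\omega u|_h\,dt$. Duality gives the control. ∎

**Proof of Theorem 1(b).** First let $b_1=b_2=0$. Choose $\mu>0$ such that $\mathcal T=\{t:|E_t|\ge\mu\}$ has positive measure, and let $t_*<T$ be a density point of $\mathcal T$. For small $\tau_0$ we have $|(t_*,t_k)\setminus\mathcal T|\le\tau_k/4$ for every $k$. So (10) holds, with a constant that depends on $E$ only through $\mu$ and $\mathcal T$.

In general, extend $b_1,b_2$ oddly to the circle. By mollification, it suffices to prove a uniform estimate for smooth coefficients. Let $g$ solve the equation with $g(0)=1$, and let $g^*$ solve the backward adjoint equation with $g^*(T)=1$. By Aronson's two-sided Gaussian bounds [Ar], both lie between positive constants depending only on $T$ and the bounds on the coefficients.

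Put
$$P=gg^*,\qquad J=a(g^*g_x-gg^*_x)+(b_1-b_2)P.$$
Direct computation gives $P_t=J_x$ and, for $z=u/g$,
$$Pz_t=(aPz_x)_x+Jz_x.$$
Multiply $g^*$ by a constant so that $\int_{\mathbb T}P=1$. There is then a family of circle diffeomorphisms $\xi(t,\cdot)$ with $\xi_x=P$ and $\xi_t=J$. In the variables $(t,\xi)$, the equation becomes
$$z_t=(aP^2z_\xi)_\xi.$$
This change of variables preserves time. It changes the norms, and the measures of the sections of $E$, by bounded factors. The first case therefore applies. ∎

## 5. A weighted estimate

Estimate (1) is enough for growth $|s|\log^p|s|$ with $p<2$. For $p=2$ with an arbitrary constant, we must let the controlled solution be much larger near $\omega$ than far from it. This requires a local version of Lemma 6. We begin with an estimate of Gaffney type.

**Lemma 7.** *Let $w$ solve the equation in (C) on $(0,\tau)\times(-r,r)$, with no boundary condition. Suppose $w(0)=0$ and $\|w(t)\|_{L^2(-r,r)}\le1$. Then, for $t\le\tau$,*
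$$\|w(t)\|_{L^2(-r/2,r/2)}\le2e^{-r^2/(32\kappa\tau)}.$$

*Proof.* Let $\beta=r/(8\kappa\tau)$, $\zeta=e^{\beta(r-|x|)}-1$ and $Y=\int_{-r}^r\zeta^2w^2$. Then
$$\dot Y\le2\kappa\int\zeta_x^2w^2\le4\kappa\beta^2(Y+1).$$
Hence $Y\le e^b-1$, where $b=r^2/(16\kappa\tau)$. On $(-r/2,r/2)$ we have $\zeta\ge e^b-1$. The squared norm in question is thus at most $\min(1,(e^b-1)^{-1})\le2e^{-b}$. ∎

**Lemma 8.** *There are $C_2\ge1$ and $\delta_0>0$, depending only on $\kappa$, with the following property. Let $I,I'\subset\mathbb T$ be adjacent arcs of length $\delta\le\delta_0$, and let*
$$\nu\ge\nu_0(\kappa,\delta),\qquad\tau=\frac{\delta^2}{24\kappa\nu},\qquad\tau\|V\|_\infty\le\nu.$$
*Every solution of $u_t-(au_x)_x+Vu=0$ on $\mathbb T$ satisfies*
$$\|u(\tau)\|_{L^2(I)}\le e^{C_2\nu}\|u\|_{L^2((0,\tau)\times I')}+e^{-\nu}\|u(0)\|_{L^2(\mathbb T)}.$$

*Proof.* Let $A=24C_1$ and $\delta_0=(22\cdot128\,\kappa A)^{-1}$. By parabolic rescaling we may assume $\delta=\delta_0$, on a circle of length at least $1$. The rescaling preserves $\nu$ and $\tau\|V\|_\infty$. It changes the observation term by a factor $\delta_0/\delta\le e^\nu$, which is absorbed in $C_2$. Choose coordinates so that $I\cup I'=[-\delta,\delta]$.

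Replace $u$ by $e^{-t\|V\|_\infty}u$, so that $M\tau\le2\nu$. Put
$$\Lambda=A\delta/\tau=24\kappa A\nu/\delta_0.$$
It suffices to show that, if $\|u(0)\|_{L^2}\le1$ and $\|u\|_{L^2((0,\tau)\times I')}\le e^{-21\Lambda}$, then $\|u(\tau)\|_{L^2(I)}\le e^{-2\nu}$.

Restrict the coefficients and $u(0)$ to $(-\frac12,\frac12)$, and let $\hat u$ be the resulting $1$-periodic solution. By Lemma 7 and the choice of $\delta_0$,
$$\|u(t)-\hat u(t)\|_{L^2(-1/4,1/4)}\le4e^{-22\Lambda}\le e^{-21\Lambda}.$$
Hence Lemma 5 applies to $\hat u$ on $I'$.

For large $\nu$, Proposition 4(ii) also applies to $\hat u$, with $\gamma=1$ and distance $3\delta$. The bad times have measure at most $3C_1\delta/\Lambda=\tau/8$. So there is $t_1\in[\tau/2,\tau]$ with $|\hat u(t_1)|\le e^{-\Lambda}$ on $[-2\delta,2\delta]$. Consequently $\|u(t_1)\|_{L^2(-2\delta,2\delta)}\le2e^{-\Lambda}$.

Split $u(t_1)$ into its parts inside and outside $(-2\delta,2\delta)$. Use contraction for the first part, and Lemma 7 with $r=2\delta$ for the second. This gives
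$$\|u(\tau)\|_{L^2(I)}\le2e^{-\Lambda}+2e^{-3\nu}\le e^{-2\nu}.\qquad∎$$

**Proposition 9.** *Let $\omega=-\omega\subset\mathbb T$ be open and nonempty, and let $K>0$. There is an even step function $\phi\ge1$, depending only on $\kappa,K,\omega$, with the following property. Let $0<T\le1$ and $\lambda\ge\lambda_0(\kappa,K,\omega,T)$, and suppose*
$$|V(t,x)|\le K\lambda^2\phi(x)^2.$$
*If $u_t-(au_x)_x+Vu=S$ on $(0,T)\times\mathbb T$, with $u(0)$ and $S$ square integrable, then*
$$\|u(T)\|_{L^1}\le\iint e^{\lambda\phi}|S|+e^{\lambda\max\phi}\|u\|_{L^2((0,T)\times\omega)}.\tag{11}$$

*Proof.* **The weight.** Put $b=C_2+2$ and $Q=2b+1$. Let $N=N(\kappa)$ be an integer chosen below, and put $C_3=(b+1)Q^N$.

Divide $\mathbb T$ into $2J$ arcs of length $\delta=1/(2J)$, with endpoints in $\delta\mathbb Z$. Take $J$ so large that one of these arcs, $I_*$, lies in $\omega$, and that
$$\delta\le\delta_0,\qquad K(C_3+1)^2Q^{2N}\delta^2\le1.\tag{12}$$
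Give each arc $I$ the index $k(I)=J-d(I)\in\{1,\dots,J\}$, where $d(I)$ is the number of steps from $I$ to the nearer of $\pm I_*$. Write $k(x)=k(I)$ for $x\in I$, and set
$$\phi(x)=(C_3+1)Q^{k(x)}.$$
For large $\lambda$ we have $\|V\|_\infty\le e^\lambda$. Put
$$X_I(s)=\|u\|_{L^2((s,T)\times I)},\qquad X(s)=\|u\|_{L^2((s,T)\times\mathbb T)}.$$

**One step towards $\omega$.** Let $\sigma\ge\lambda$. Let $I$ have index $k<J$, and let $I'$ be a neighbour of index $k+1$. Put $\nu=\sigma Q^k$ and $\tau=\delta^2/(24\kappa\nu)$. Let $\Omega$ be the union of the arcs within $N$ steps of $I$. By (12), $\tau\|V\mathbf 1_\Omega\|_\infty\le\nu$.

Regard $u$ as a solution with potential $V\mathbf 1_\Omega$ and source $\tilde S=S-V\mathbf 1_{\Omega^c}u$. By Aronson's bound [Ar], the fundamental solution for this potential, over a time $t'\le\tau$, is at most
$$Ce^\nu (t')^{-1/2}\exp\big(-\operatorname{dist}(x,y)^2/(Ct')\big).$$
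Its $L^2(I\cup I')$ norm in $x$ is at most $Ce^\nu(t')^{-1/4}$. For $y\notin\Omega$ there is an additional factor $e^{-c(N-1)^2\nu}$. Fix $N$ so that this factor is at most $e^{-(C_2+4)\nu}$.

For fixed $s\ge0$, define
$$\mathcal M(t)=Ce^\nu\int_s^t(t-t')^{-1/4}\Big(\int_\Omega|S(t')|+e^{-(C_2+4)\nu}\int_{\Omega^c}|\tilde S(t')|\Big)dt'.$$
Young's inequality gives
$$\|\mathcal M\|_{L^2(s,T)}\le Ce^\nu\Big(\|\mathbf 1_\Omega S\|_{L^1}+e^{-(C_2+4)\nu}\big(\|S\|_{L^1}+e^\lambda X(s)\big)\Big).$$

Let $t\in(s+\tau,T)$. On $(t-\tau,t)$, compare $u$ with the source-free solution that starts from $u(t-\tau)$. By Duhamel's formula, their difference is bounded in $L^2(I\cup I')$ by $\mathcal M$. Lemma 8 therefore gives
$$\|u(t)\|_{L^2(I)}\le\mathcal M(t)+e^{C_2\nu}\big(X_{I'}(s)+\|\mathcal M\|_{L^2}\big)+e^{-\nu}\|u(t-\tau)\|_{L^2}.$$
Taking the $L^2$ norm in $t$, we get, for large $\lambda$,
$$X_I(s+\tau)\le e^{b\nu}\big(X_{I'}(s)+\|\mathbf 1_\Omega S\|_{L^1}\big)+2e^{-\nu}\big(X(s)+\|S\|_{L^1}\big).\tag{13}$$

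**The chain.** Iterate (13) from any arc until $\pm I_*$ is reached. The delays $\tau$ add up to at most $1/\sigma$. The factor accumulated before index $k$ is at most
$$\exp\Big(b\sigma\sum_{1\le j<k}Q^j\Big)\le e^{\sigma Q^k/2}.$$
So each resulting coefficient of $X(s)$ is at most $2e^{-\sigma Q^k/2}\le2e^{-3\sigma}$. On the set $\Omega$ used at index $k$, we have $(b+1)Q^k\le C_3Q^{k(x)}$. Summing over all arcs gives, for $\sigma\ge\lambda$ and $0\le s\le T-1/\sigma$,
$$X(s+1/\sigma)\le C_J\mathcal R(\sigma)+e^{-\sigma}X(s).\tag{14}$$
Here $C_J$ depends only on $J$, and
$$\mathcal R(\sigma)=\iint e^{C_3\sigma Q^{k(x)}}|S|+e^{C_3\sigma Q^J}\|u\|_{L^2((0,T)\times\omega)}.$$

**Removing the remainder.** Put
$$\eta=(2C_3Q^J)^{-1},\qquad \sigma_j=\lambda(1+\eta)^j,\qquad s_j=\sum_{i\ge j}1/\sigma_i.$$
Then $\mathcal R(\sigma_{j+1})\le e^{\sigma_j/2}\mathcal R(\sigma_j)$. Also $s_0=(1+\eta)/(\eta\lambda)\le T/2$ for large $\lambda$. Iterating (14), and using $X(0)<\infty$, we obtain
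$$X(T/2)\le C_J\sum_{j\ge0}e^{-(\sigma_0+\dots+\sigma_{j-1})}\mathcal R(\sigma_j)\le2C_J\mathcal R(\lambda).$$

Finally, let $\theta=(K\lambda^2\max\phi^2)^{-1}$, which is at most $T/2$ for large $\lambda$. For $t\in(T-\theta,T)$ we have $\|u(T)\|_{L^1}\le e(\|u(t)\|_{L^1}+\|S\|_{L^1})$. Averaging in $t$ gives
$$\|u(T)\|_{L^1}\le e\,\theta^{-1/2}X(T/2)+e\|S\|_{L^1}\le e^\lambda\mathcal R(\lambda).$$
This implies (11). ∎

## 6. Nonlinear equations

We follow the fixed-point scheme of [FZ2], with a pointwise weighted bound on the state.

**Proof of Theorem 2.** We may assume $T\le1$, since a solution that reaches zero can be continued by zero. Let $R=1+\|y_0\|_\infty$.

Apply Proposition 9 with $4K$ in place of $K$. Since $\phi$ is even, odd reflection gives the corresponding Dirichlet estimate on $(0,1)$. We keep the name $\phi$ for the rescaled weight. Fix $\lambda\ge\lambda_0$ so large that
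$$\log(e+Re^{\lambda\phi})\le2\lambda\phi.\tag{15}$$

*The linear problem.* Let $\kappa^{-1}\le a(t,x)\le\kappa$ and $|V|\le4K\lambda^2\phi^2$. Let $\varphi$ solve
$$-\varphi_t-(a\varphi_x)_x+V\varphi=S,$$
with arbitrary square integrable $S$ and $\varphi(T)$. After time reversal, (11) gives
$$\Big|\int y_0\varphi(0)\Big|\le R\iint e^{\lambda\phi}|S|+R'\|\varphi\|_{L^2((0,T)\times\omega)},$$
where $R'$ is independent of $a$ and $V$. By the Hahn–Banach theorem there are $y$ and $v$ such that
$$|y|\le Re^{\lambda\phi},\qquad\|v\|_{L^2}\le R',\tag{16}$$
and $\int y_0\varphi(0)=\iint yS-\iint\mathbf 1_\omega v\varphi$ for all such $\varphi$.

Let $Y$ be the solution of the forward equation with initial value $y_0$ and control $v$. Integration by parts gives
$$\int Y(T)\varphi(T)+\iint(Y-y)S=0.$$
Hence $Y=y$ and $y(T)=0$.

*The fixed point.* Suppose first that $f=sG(t,x,s)$, where $G$ is continuous in $s$ and $|G|\le K\log^2(e+|s|)$. Let
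$$Z=\{\bar y\in L^2(Q_T):|\bar y|\le Re^{\lambda\phi}\}.$$
For $\bar y\in Z$, consider the linear equation with diffusion $a(t,x,\bar y)$ and potential $G(t,x,\bar y)$. Let $\Gamma(\bar y)$ be the set of its controlled trajectories from $y_0$ to $0$ that satisfy (16). This is a convex subset of $Z$, and it is nonempty by (15).

All these trajectories lie in one bounded subset of $L^2(0,T;H^1_0)\cap H^1(0,T;H^{-1})$. They therefore lie in one compact subset of $L^2(Q_T)$.

The graph of $\Gamma$ is closed. Indeed, let $\bar y_j\to\bar y$ and $y_j\to y$ in $L^2$, with $y_j\in\Gamma(\bar y_j)$. Along a subsequence, the coefficients converge boundedly almost everywhere, while $\partial_xy_j$, $\partial_ty_j$ and the controls converge weakly. So the equation, the endpoint values and (16) pass to the limit.

Kakutani's theorem gives $y\in\Gamma(y)$, which is the required solution.

For general $f$, apply this with $G_\epsilon=sf/(s^2+\epsilon)$. The bounds (16) do not depend on $\epsilon$, and the same compactness argument lets $\epsilon\to0$. ∎

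**Proof of Theorem 3(b).** Let $M=K\log^p(e+e^\lambda)$ and $T_*=\min(1,T,M^{-1/2})$. For a continuous vector function $\bar y$ with $|\bar y_i|\le e^\lambda$, apply Theorem 3(a) on $(0,T_*)$ with $V=G(\bar y)$.

By Duhamel's formula and (2), both the norm of the control and the sup norm of the state are at most
$$R\exp\big(C(1+1/T+\sqrt M)\big),\qquad C=C(\kappa,|\omega|).$$
Since $\sqrt M=o(\lambda)$, this is at most $e^\lambda$ for some $\lambda$ independent of the mesh. Kakutani's theorem applies as above, with compactness in $C([0,T_*];\mathbb R^{n-1})$ given by the Arzelà–Ascoli theorem. Extend the state and the control by zero after $T_*$. ∎
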